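\documentclass{article}
\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem*{question*}{Main problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\HS}{\mathrm{HS}}

\title{Learning a random automaton from random words in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Attach an independent uniform function $[n]\to[n]$ to each letter of a fixed alphabet. The result is a random deterministic automaton, on which words act by composition. Chapuy and Perarnau recently asked whether a hidden word can be recovered from the function it induces. We study the converse question, where the words are known and the automaton is hidden: one is shown uniformly random words, and told only which of them are accepted. Whether a random automaton can be learned efficiently from such examples has been an open problem in learning theory.

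We prove that it can. With high probability over the transitions, and for every choice of initial and accepting states, acceptance can be predicted with error at most $\epsilon$ in time polynomial in $n$, $1/\epsilon$ and the length of the examples. If the accepting states are random too, and the examples have length at least $C\log n$, the minimal automaton of the recurrent part is recovered exactly. The proof rests on a spectral gap for two states reading the same random word, which lets us extrapolate from suffixes of logarithmic length to words long enough to synchronize the automaton.
\end{abstract}

\section{Main question and main results}\label{sec:intro}

\subsection{Presentation of the problem}

Fix an alphabet $\Sigma$ with $r\geq2$ letters, and call \emph{states} the elements of $[n]=\{1,\dots,n\}$. Each letter $c\in\Sigma$ is given a function $\mathbf c:[n]\to[n]$. These $r$ functions, the \emph{transitions}, are independent and uniform. A word $w$ induces a function $\mathbf w:[n]\to[n]$, obtained by applying its letters from left to right, and we write $x\cdot w:=\mathbf w(x)$.

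Chapuy and Perarnau~\cite{CP26} investigate what $\mathbf w$ says about a hidden word $w$. They show that non-isomorphic words can be told apart from boundedly many samples, by means of second-order effects caused by colliding trajectories. In this paper we exchange the known and the unknown. We see the words, we see a single bit of each function $\mathbf w$, and we look for the transitions.

Choose an initial state $x_0$ and a \emph{labelling} $\varphi:[n]\to\{-1,1\}$, whose positive values mark the accepting states. An \emph{example of length $m$} is a pair
\[
\bigl(z,\ \varphi(x_0\cdot z)\bigr),\qquad z\text{ uniform in }\Sigma^m .
\]
The learner receives independent examples for one and the same automaton. It sees no state and no label of a prefix, and it cannot choose the words.

\begin{question*}[\bf Learning a random automaton]
Can one, in polynomial time, use such examples to predict the label of a new random word? Can one reconstruct the automaton?
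\end{question*}

If $m=O(\log n)$, polynomially many examples contain all words of length $m$, and prediction is trivial. For larger $m$ the statistical problem remains easy, since there are only $e^{O(n\log n)}$ automata, and the difficulty is computational. Fish and Reyzin~\cite{FR17}, who presented the question as an open problem, noted that neither a non-trivial lower bound nor an improvement on brute force was known. We answer both parts of it positively.

\subsection{Main results}

Asymptotics are for $n\to\infty$, and all constants and polynomials may depend on $r$. We write \emph{w.h.p.}\ for ``with probability tending to $1$''. The symbol $\bbE_{|w|=s}$ denotes an average over $\Sigma^s$, and $\bbE_c$ an average over $\Sigma$, with the transitions held fixed. On vectors $\|\cdot\|$ is the Euclidean norm, and on matrices it is the operator norm.

\subsubsection{Predicting the labels}

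\begin{theorem}[\bf Polynomial-time learning]\label{thm:learn}
There is a randomized algorithm such that w.h.p.\ the transitions have the following property. Let $x_0$, $\varphi$, $m\geq1$ and $\epsilon\in(0,1)$ be arbitrary. Given $n,m,\epsilon$ and access to examples of length $m$, the algorithm runs in time polynomial in $n$, $m$ and $1/\epsilon$. With probability at least $1-\epsilon$, it returns a function $H:\Sigma^m\to\{-1,1\}$, computable in polynomial time, such that
\[
H(z)=\varphi(x_0\cdot z)\quad\text{for all but a fraction $\epsilon$ of the words }z\in\Sigma^m .
\]
\end{theorem}

Only the transitions are random here. The initial and accepting states may be chosen by an adversary who knows them.

\subsubsection{Reconstructing the automaton}

A word $w$ is \emph{synchronizing} if $\mathbf w$ is constant. If such a word exists, as it does w.h.p., there is a unique minimal non-empty set of states closed under all letters. We call it the \emph{core}. Two states $x,y$ are \emph{equivalent} if $\varphi(x\cdot w)=\varphi(y\cdot w)$ for every word $w$. The \emph{reduced core} is the labelled automaton obtained from the core by identifying equivalent states. It has no distinguished initial state.

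\begin{theorem}[\bf Exact reconstruction]\label{thm:exact}
There are a constant $C$ and a randomized algorithm with the following property. Let the labels $\varphi(x)$ be independent and uniform, and let $m\geq C\log n$. Given $n$ and access to examples of length $m$, the algorithm runs in time polynomial in $n$ and $m$, and w.h.p.\ returns an automaton isomorphic to the reduced core.
\end{theorem}

For long examples this is all that can be recovered: a long random word is synchronizing, and its label is then determined by the reduced core.

\subsubsection{Two states reading the same word}

Both results come from one property of the transitions. For $d\in\{1,2\}$, let $\Omega_d$ be the set of $d$-tuples of distinct states. Words act on tuples entry by entry. Define a matrix indexed by $\Omega_d$ by
\[
M_d(p,q):=\tfrac1r\,\bigl|\{c\in\Sigma: p\cdot c=q\}\bigr| .
\]
Thus $M_1$ describes a state reading a random word, and $M_2$ describes two states reading the \emph{same} random word, killed when they merge.

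\begin{theorem}[\bf Spectral gap]\label{thm:gap}
W.h.p., for $d\in\{1,2\}$ there are $\lambda_d\in(0,1]$ and a real matrix $\Pi_d$ of rank one such that
\begin{equation}\label{eq:gap}
\|M_d^s-\lambda_d^s\,\Pi_d\|\leq n^2\,2^{-s/10}\qquad\text{for all }s\geq0,
\end{equation}
and moreover $\lambda_2\leq1-\frac1{3n}$.
\end{theorem}

We call the transitions \emph{regular} if $n\geq16$ and the conclusion of Theorem~\ref{thm:gap} holds. The algorithm of Theorem~\ref{thm:learn} succeeds for all regular transitions.

Here is the idea. Let $f(w)$ be the mean label of the very long words that end with $w$. If $|w|=O(\log n)$, then $f(w)$ can be measured to any inverse polynomial precision. If $w$ is random and much longer than $n\log n$, then $f(w)$ is the label itself. So the task is to extrapolate $f$. We do this by fitting a linear recursion to the short words, under the constraint that it does not expand mean squares. Theorem~\ref{thm:gap} gives a monotonicity inequality (Lemma~\ref{lem:mono}), which we use twice. It shows that a good fit exists, and that every good fit on short words remains good on long ones.

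\subsection{Random automata, learning theory, and comments}

The inference of typical automata goes back to Trakhtenbrot and Barzdin~\cite{TB73}, who showed that they can be reconstructed from the labels of all words of logarithmic length. Lang~\cite{La92} reported experiments with sparse random samples. The efficient algorithms known so far use more information than we allow. Angluin's algorithm~\cite{An87} chooses its own queries. Freund et al.~\cite{FKRRSS} learn randomly labelled automata from the labels of all prefixes of a random word. Angluin and Chen~\cite{AC15} learn random automata from uniform words when the final state of each example is revealed. To our knowledge, Theorem~\ref{thm:learn} gives the first polynomial-time algorithm that uses labels alone.

There is evidence that both sources of randomness are needed. Learning arbitrary automata is cryptographically hard~\cite{KV94}, and remains hard for uniform examples if suitable local pseudorandom generators exist~\cite{DV21}. Random automata cannot be learned with polynomially many statistical queries when the law of the examples is arbitrary~\cite{AEKR10}.

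The problem has also motivated work in probability. The ergodicity, diameter and stationary law of a random automaton are studied in~\cite{Ba13,ABP20}. Quattropani and Sau~\cite{QS23} determine the meeting time of two independent walks, in connection with the approach proposed in~\cite{FR17}. The existence of synchronizing words is due to Berlinkov~\cite{Be16}, and short ones are constructed in~\cite{Ni19,CP25}. We prove directly what we need about mixing and synchronization. The only result on random automata that we import is the diameter bound of~\cite{ABP20}, for Theorem~\ref{thm:exact}.

Several of our tools have well-known ancestors. The proof of Theorem~\ref{thm:gap} is a non-symmetric version of the path counting of Broder and Shamir~\cite{BS87}, with collisions counted as in the study of cycles in~\cite{CP26}. Learning a linear recursion from short words is the principle of spectral learning~\cite{HKZ12,BCLQ14}, and windows of logarithmic length are used for hidden Markov models in~\cite{SKLV17}. Guarantees of this kind rely on lower bounds for singular values, which we do not need. Convex formulations of the fit appear in~\cite{BQC12}, and stability constraints are common in system identification, see e.g.~\cite{SBG07}.

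The degree of our polynomial bounds is very large, and we make no claim of practicality. The method also says nothing about automata whose letters are random permutations, in which trajectories never merge.

\subsection{Plan of the paper}

Section~\ref{sec:gap} proves Theorem~\ref{thm:gap}. Section~\ref{sec:regular} derives three consequences of regularity. Section~\ref{sec:extrapolate} describes and analyses the extrapolation procedure. Theorems~\ref{thm:learn} and~\ref{thm:exact} are deduced in Section~\ref{sec:proofs}.

\section{Spectral gap and proof of Theorem~\ref{thm:gap}}\label{sec:gap}

In this section $\bbP$ and $\bbE$ refer to the random transitions.

\subsection{Hits}\label{subsec:hits}

Consider at most four walks, each specified in advance by a starting state and a word of length at most $T$. Reveal them one after the other, step by step. A step is \emph{fresh} if it uses a pair (state, letter) that no earlier step has used. Given the past, the endpoint of a fresh step is uniform in $[n]$. A \emph{hit} is a fresh step that ends at a starting state or at a state visited earlier. Let $h$ be the number of hits. There are at most $4T$ steps, and each is a hit with conditional probability at most $(4T+4)/n$. Hence, for fixed $i$,
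\begin{equation}\label{eq:hits}
\bbP(h\geq i)=O\bigl(T^{2i}/n^i\bigr).
\end{equation}

Let $\Gamma$ be the directed multigraph formed by the starting states and the transitions used. Each fresh step adds an edge, and it adds a vertex unless it is a hit. So if there are $k$ distinct starting states,
\begin{equation}\label{eq:euler}
h=k-\mathrm{comp}(\Gamma)+\mathrm{cyc}(\Gamma),
\end{equation}
where $\mathrm{comp}$ and $\mathrm{cyc}$ are the numbers of components and of independent cycles of the underlying undirected multigraph.

We will also use the following immediate bound. Specify $i$ steps in advance, and for each a target state determined by the earlier steps. The probability that all $i$ steps are fresh and reach their targets is at most $n^{-i}$.

\subsection{Two words with the same endpoint}

\begin{lemma}[\bf Coincidences]\label{lem:coincide}
Let $u\neq v$ be words of length $T$, and let $j$ be the length of their longest common suffix. Let $d\in\{1,2\}$ and $p,p'\in\Omega_d$. Then, uniformly in $u$ and $v$,
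\begin{equation}\label{eq:same}
\bbP(p\cdot u=p\cdot v\in\Omega_d)\leq\Bigl(\frac{j+1}n\Bigr)^d+O\Bigl(\frac{T^{2d+2}}{n^{d+1}}\Bigr).
\end{equation}
If $p$ and $p'$ have no entry in common, then
\begin{equation}\label{eq:different}
\bbP(p\cdot u=p'\cdot v\in\Omega_d)\geq\Bigl(\frac{j+1}n\Bigr)^d\Bigl(1-O\Bigl(\frac{T^2}n\Bigr)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Write $p=(p_i)_{i\leq d}$ and $p'=(p'_i)_{i\leq d}$. In both parts we reveal the $d$ walks reading $u$ first, and then the $d$ walks reading $v$.

We start with~\eqref{eq:same}. By~\eqref{eq:hits} it is enough to consider outcomes with $p\cdot u=p\cdot v\in\Omega_d$ and $h\leq d$. The two walks from $p_i$ are distinct directed walks with the same length and the same endpoints. In a tree, a directed walk is determined by its endpoints. So every component of $\Gamma$ contains a cycle, and by~\eqref{eq:euler} every component contains exactly one. This cycle is not directed: otherwise a directed walk in the component would be determined by its endpoints and its number of turns around the cycle, hence by its endpoints and its length. Thus $\Gamma$ has no directed cycle, and all the walks are simple paths.

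Let $\alpha$ be the longest common prefix of $u$ and $v$. The two paths from $p_i$ separate at $p_i\cdot\alpha$. Up to their next common vertex they form a cycle, whose only source is $p_i\cdot\alpha$. After that they coincide, as there is no second cycle in the component. Let $\ell_i$ be the length of their common final part. It spells a common suffix of $u$ and $v$, so $0\leq\ell_i\leq j$.

If $d=2$, then $p_1$ and $p_2$ lie in different components. Otherwise the two cycles just found would be equal, which gives $p_1\cdot\alpha=p_2\cdot\alpha$ and contradicts $p\cdot u\in\Omega_2$. It follows that, for each $i$, step number $T-\ell_i$ of the walk reading $v$ from $p_i$ is fresh. It ends at the state reached after $T-\ell_i$ steps by the walk reading $u$ from $p_i$. For given $(\ell_i)_{i\leq d}$ this has probability at most $n^{-d}$, and summing over the $(j+1)^d$ choices proves~\eqref{eq:same}.

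For~\eqref{eq:different}, fix $(\ell_i)\in\{0,\dots,j\}^d$, and note that $j<T$. Consider the following event. For each $i$, step number $T-\ell_i$ of the walk reading $v$ from $p'_i$ lands on the state reached after $T-\ell_i$ steps by the walk reading $u$ from $p_i$, and there are no other hits. This event has probability at least $n^{-d}(1-O(T^2/n))$. On it, each walk reading $v$ follows its partner to the end, so $p\cdot u=p'\cdot v\in\Omega_d$. These $(j+1)^d$ events are disjoint.
\end{proof}

\subsection{Approximation by a matrix of rank one}

Fix $d\in\{1,2\}$, write $M=M_d$ and $\Omega=\Omega_d$, and take $T=\lceil3\log_2n\rceil$. Merged states never separate, so $M^T(p,q)$ is the fraction of the words $u\in\Sigma^T$ with $p\cdot u=q$. Let the row vector $\sigma$ be the average of the rows of $M^T$. With $\one$ the all-one column vector, write
\[
M^T=\one\sigma+E .
\]

\begin{lemma}\label{lem:rankone}
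W.h.p., $\|E\|\leq n^{-2/5}$, $\|\one\sigma\|\leq\log n$ and $\sigma\one\geq1/2$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|_{\HS}$ be the Hilbert--Schmidt norm. Since $\sigma$ is the average row,
\[
\|E\|_{\HS}^2=\|M^T\|_{\HS}^2-|\Omega|\,\|\sigma\|^2 .
\]
Let $p,p'\in\Omega$ and $u,v\in\Sigma^T$ be independent and uniform. Given the transitions, $\|M^T\|_{\HS}^2/|\Omega|$ is the probability that $p\cdot u=p\cdot v\in\Omega$, and $\|\sigma\|^2$ is the probability that $p\cdot u=p'\cdot v\in\Omega$.

Let $K$ be the mean of $\one_{u\neq v}\,(j+1)^d$, with $j$ as in Lemma~\ref{lem:coincide}. Then $K=O(1)$, because $j$ has a geometric tail. We have $u=v$ with probability $r^{-T}\leq n^{-3}$, and $p,p'$ share an entry with probability $O(1/n)$. So Lemma~\ref{lem:coincide} gives
\[
\frac{\bbE\|M^T\|_{\HS}^2}{|\Omega|}\leq\frac K{n^d}+O\Bigl(\frac{T^6}{n^{d+1}}\Bigr),
\qquad
\bbE\|\sigma\|^2\geq\frac K{n^d}-O\Bigl(\frac{T^2}{n^{d+1}}\Bigr).
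\]
As $|\Omega|\leq n^d$, we get $\bbE\|E\|_{\HS}^2=O(T^6/n)$ and $\bbE\|\one\sigma\|^2\leq\bbE\|M^T\|_{\HS}^2=O(1)$.

Finally, $1-\sigma\one$ is the probability that $p\cdot u\notin\Omega$. This event requires a hit, so $\bbE[1-\sigma\one]=O(T^2/n)$. The three claims follow from Markov's inequality.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:gap}]
Assume the conclusion of Lemma~\ref{lem:rankone}, with $n$ large, and put $\rho=n^{-1/3}$. For a complex number $\zeta$ with $|\zeta|=\rho$, the matrix
\[
(\zeta-\one\sigma)^{-1}=\frac1\zeta\Bigl(I+\frac{\one\sigma}{\zeta-\sigma\one}\Bigr)
\]
has norm at most $4\rho^{-1}\log n=o(n^{2/5})$. By a Neumann series, for every $\tau\in[0,1]$ the matrix $\zeta-\one\sigma-\tau E$ has an inverse of norm at most $8\rho^{-1}\log n$. So no eigenvalue of $\one\sigma+\tau E$ crosses the circle $|\zeta|=\rho$ as $\tau$ goes from $0$ to $1$. Hence $M^T$, like $\one\sigma$, has exactly one eigenvalue outside this circle, counted with multiplicity.

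Let $\Pi$ be the corresponding spectral projector, which has rank one. For every integer $q\geq0$,
\[
\|M^{qT}(I-\Pi)\|=\Bigl\|\frac1{2\pi i}\oint_{|\zeta|=\rho}\zeta^q(\zeta-M^T)^{-1}\,d\zeta\Bigr\|\leq8\rho^q\log n .
\]
The matrix $M$ commutes with $\Pi$, so $M\Pi=\lambda\Pi$ for some $\lambda$, and $\lambda$ is the only eigenvalue of $M$ of maximal modulus. Since $M$ is non-negative and substochastic, the Perron--Frobenius theorem gives $\lambda\in(0,1]$, and $\Pi=\lim_s\lambda^{-s}M^s$ is real.

Every power of $M$ is substochastic, so its norm is at most $|\Omega|^{1/2}\leq n$. Taking $q=\lfloor s/T\rfloor$, we obtain
\[
\|M^s-\lambda^s\Pi\|\leq 8n\,(\log n)\,n^{1/3}\,n^{-s/(3T)}\leq n^2\,2^{-s/10}.\qedhere
\]
\end{proof}

\subsection{The merging rate}

It remains to bound $\lambda_2$. Take $s=\lceil60\log_2n\rceil$. Given the transitions, let $\kappa$ be the probability that a uniform pair in $\Omega_2$, reading a uniform word of length $s+1$, merges exactly at the last letter.

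\begin{lemma}\label{lem:kappa}
W.h.p., $\kappa\geq\frac1{2n}$.
\end{lemma}

\begin{proof}
Reveal the first walk and then the second. Suppose that there is no hit before the last step of the second walk, and that this step lands on the endpoint of the first. Then the pair merges at the last letter. Hence $\bbE\kappa\geq(1-O(s^2/n))/n$.

Next, $\bbE\kappa^2$ is the probability that two independent pairs, reading two independent words, both merge at the last letter. Suppose first that the four starting states are distinct. Then $\Gamma$ has at most two components, so $h\geq2$ by~\eqref{eq:euler}. If $h=2$, then $\Gamma$ consists of two trees, one for each pair. In each tree the two walks reach their common endpoint by different edges, and neither visits this endpoint twice. So the last step of the second walk of each pair is fresh and reaches a prescribed target. This has probability at most $n^{-2}$. The outcomes with $h\geq3$ have probability $O(s^6/n^3)$.

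There are three distinct starting states with probability $O(1/n)$, and two with probability $O(1/n^2)$. In these cases $\Gamma$ must be connected, which forces $h\geq2$ and $h\geq1$ respectively. By~\eqref{eq:hits} they contribute $O(s^4/n^3)$. Thus $\bbE\kappa^2\leq(1+o(1))/n^2$, and Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:gap}]
Let $\mu$ be the uniform probability vector on $\Omega_2$, so that $\|\mu\|\,\|\one\|=1$. For $s'\in\{s,s+1\}$, \eqref{eq:gap} shows that $\mu M_2^{s'}\one$ is within $n^{-4}$ of $\lambda_2^{s'}\mu\Pi_2\one$. Since $\mu M_2^s\one\leq1$,
\[
\kappa=\mu M_2^s\one-\mu M_2^{s+1}\one\leq(1-\lambda_2)(1+n^{-4})+2n^{-4}.
\]
With Lemma~\ref{lem:kappa}, this gives $1-\lambda_2\geq\frac1{3n}$ w.h.p.
\end{proof}

\section{Consequences of regularity}\label{sec:regular}

From now on the transitions are fixed and regular. Measures on $[n]$ are row vectors, functions on $[n]$ are column vectors, and $\delta_x$ is the point mass at $x$. For a word $w$, let $P_w$ be the matrix with $\delta_xP_w=\delta_{x\cdot w}$. Then $P_{uv}=P_uP_v$ and $M_1=\bbE_cP_c$. We put
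\[
\eta_s:=n^3\,2^{-s/10}.
\]

\begin{lemma}[\bf Mixing and synchronization]\label{lem:mix}
There is a probability vector $\pi$ with $\pi M_1=\pi$ such that $\|\delta_xM_1^s-\pi\|_1\leq\eta_s$ for all $x$ and $s$. Moreover, a uniform word of length $s$ fails to be synchronizing with probability at most $n^5e^{-s/(3n)}$.
\end{lemma}

\begin{proof}
Since $M_1$ is stochastic, \eqref{eq:gap} forces $\lambda_1=1$. Then $\Pi_1=\lim_sM_1^s$ is stochastic of rank one, so all its rows are equal to a stationary vector $\pi$. The first claim follows from~\eqref{eq:gap} and $\|\cdot\|_1\leq\sqrt n\,\|\cdot\|$.

A word is not synchronizing if and only if some pair in $\Omega_2$ does not merge. By a union bound, this has probability at most $n^2\|M_2^s\|$. Taking $s=0$ in~\eqref{eq:gap} gives $\|\Pi_2\|\leq n^2+1$. Therefore $\|M_2^s\|\leq3n^2e^{-s/(3n)}$.
\end{proof}

Call a row vector $\nu$ \emph{balanced} if its entries sum to zero. For such a vector and a function $g$, set
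\[
e_s(\nu,g):=\bbE_{|w|=s}\,(\nu P_wg)^2 .
\]
The next lemma is the key to the algorithm. It says that a difference between two measures which is invisible after logarithmically many random letters does not become visible later.

\begin{lemma}[\bf Second moments do not grow]\label{lem:mono}
For every balanced $\nu$, every $g\in\bbR^n$ and all $s\geq t\geq0$,
\[
e_s(\nu,g)\leq e_t(\nu,g)+\eta_t\,\|\nu\|^2\,\|g\|^2 .
\]
\end{lemma}

\begin{proof}
Because $\nu$ is balanced,
\[
(\nu P_wg)^2=-\frac12\sum_{x\neq y}\nu(x)\nu(y)\bigl(g(x\cdot w)-g(y\cdot w)\bigr)^2 .
\]
Pairs that merge contribute zero. So $e_s(\nu,g)=\xi M_2^s\Delta$, where the vectors $\xi$ and $\Delta$ on $\Omega_2$ are given by $\xi(x,y)=-\frac12\nu(x)\nu(y)$ and $\Delta(x,y)=(g(x)-g(y))^2$. We have $\|\xi\|\leq\frac12\|\nu\|^2$. Since $\Delta(x,y)\leq2g(x)^2+2g(y)^2$, we also have $\|\Delta\|\leq4\sqrt n\,\|g\|^2$.

Put $a=\xi\Pi_2\Delta$ and $b=\frac12\eta_t\|\nu\|^2\|g\|^2$. By~\eqref{eq:gap} and $n\geq16$, we have $|e_s-a\lambda_2^s|\leq b$ for all $s\geq t$. If $a\geq0$, then $e_s\leq a\lambda_2^t+b\leq e_t+2b$. If $a<0$, then $e_s\leq b$, which suffices since $e_t\geq0$.
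\end{proof}

\section{From short words to long words}\label{sec:extrapolate}

Define, for every word $w$,
\[
f(w):=\pi P_w\varphi .
\]
This section is devoted to the following statement.

\begin{proposition}[\bf Extrapolation]\label{prop:extrapolate}
Let $t$ be an integer such that $\gamma^2:=n\eta_t\leq1$, let $m\geq3t+2$, and let $\beta\in(0,1)$. From examples of length $m$, in time polynomial in $r^t$, $m$ and $\log(1/\beta)$, one can compute a description of a function $\tilde f$ on the words of length at least $t$. The value $\tilde f(w)$ can be computed in time polynomial in these quantities and $|w|$. With probability at least $1-\beta$,
\[
\bbE_{|w|=s}\bigl(\tilde f(w)-f(w)\bigr)^2\leq400\,\gamma^2s^3\qquad\text{for all }s\geq t .
\]
\end{proposition}

\subsection{The algorithm}

Let $\cH$ be the space of real functions on $\Sigma^t$, with norm $\|F\|_\cH^2=\bbE_{|v|=t}F(v)^2$. Let $\cH^\Sigma$ be the space of families $(F_c)_{c\in\Sigma}$ in $\cH$, with squared norm $\bbE_c\|F_c\|_\cH^2$. A family $A=(A_c)_{c\in\Sigma}$ of linear maps $\cH\to\cH$ is \emph{stable} if
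\begin{equation}\label{eq:stable}
\bbE_c\|A_cF\|_\cH^2\leq\|F\|_\cH^2\qquad\text{for all }F\in\cH .
\end{equation}
For every word $u$, define $h_u\in\cH$ by $h_u(v):=f(uv)-f(v)$. We look for a stable family such that $h_{uc}$ is close to $A_ch_u+h_c$.

\medskip\noindent\textbf{Step 1: measuring.}
For each word $w$ with $|w|\leq2t+2$, let $\hat f(w)$ be the empirical mean, over $N$ examples, of
\[
r^{|w|}\,\varphi(x_0\cdot z)\,\one_{\{z\text{ ends with }w\}} .
\]
The expectation of this variable is $\delta_{x_0}M_1^{m-|w|}P_w\varphi$. By Lemma~\ref{lem:mix} it is within $\eta_t\leq\gamma/2$ of $f(w)$. By Hoeffding's inequality, some $N=O\bigl(r^{4t}\gamma^{-2}(t+\log(1/\beta))\bigr)$ ensures that, with probability at least $1-\beta$,
\begin{equation}\label{eq:measured}
|\hat f(w)-f(w)|\leq\gamma\qquad\text{whenever }|w|\leq2t+2 .
\end{equation}
Note that $\gamma^{-2}\leq r^t$. For $|u|\leq t+2$, put $\hat h_u(v):=\hat f(uv)-\hat f(v)$.

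\medskip\noindent\textbf{Step 2: fitting.}
Compute a stable family $\hat A$ that minimizes, up to an additive error $\gamma^2$, the quantity
\[
\hat\cL(A):=\bbE_{|u|=t+1}\,\bbE_c\,\|A_c\hat h_u+\hat h_c-\hat h_{uc}\|_\cH^2 .
\]
This is a convex quadratic function of $r^{2t+1}$ real variables. The constraint~\eqref{eq:stable} says that the matrix obtained by stacking the $A_c$ has operator norm at most $\sqrt r$. So a suitable $\hat A$ with rational entries can be found in polynomial time, for instance by the ellipsoid method~\cite{GLS88}.

\medskip\noindent\textbf{Step 3: extrapolating.}
Set $\tilde h_\varnothing:=0$ for the empty word, and recursively
\[
\tilde h_{uc}:=\hat A_c\tilde h_u+\hat h_c .
\]
For $w=uv$ with $|v|=t$, output $\tilde f(w):=\tilde h_u(v)+\hat f(v)$. With a common denominator for the data, the bit sizes in this recursion grow linearly with $|u|$, so the evaluation takes polynomial time.

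\subsection{Existence of a good fit}

For a row vector $\nu$, define $Y\nu\in\cH$ by $(Y\nu)(v):=\nu P_v\varphi$. For a word $u$, let $\nu_u:=\pi P_u-\pi$. This vector is balanced, and $\|\nu_u\|^2\leq2$ since it is a difference of two probability vectors. We have $h_u=Y\nu_u$ and $\nu_{uc}=\nu_uP_c+\nu_c$.

To a stable family $A$ we associate the linear map
\[
R_A:\bbR^n\to\cH^\Sigma,\qquad R_A\nu:=\bigl(A_cY\nu-Y(\nu P_c)\bigr)_{c\in\Sigma}.
\]
Its true one-step error on prefixes of length $s$ is then
\[
\cL_s(A):=\bbE_{|u|=s}\,\bbE_c\,\|A_ch_u+h_c-h_{uc}\|_\cH^2=\bbE_{|u|=s}\|R_A\nu_u\|_{\cH^\Sigma}^2 .
\]

\begin{lemma}\label{lem:exists}
There is a stable family $A^*$ with $\cL_{t+1}(A^*)\leq2\gamma^2$.
\end{lemma}

\begin{proof}
The argument is that of Douglas's factorization lemma~\cite{Do66}. Let $\nu$ be balanced. As $\|\varphi\|^2=n$, Lemma~\ref{lem:mono} gives
\[
\bbE_c\|Y(\nu P_c)\|_\cH^2=e_{t+1}(\nu,\varphi)\leq e_t(\nu,\varphi)+\gamma^2\|\nu\|^2=\|Y\nu\|_\cH^2+\|\gamma\nu\|^2 .
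\]
Hence $(Y\nu,\gamma\nu)\mapsto(Y(\nu P_c))_c$ is a linear map of norm at most $1$ from a subspace of $\cH\oplus\bbR^n$ to $\cH^\Sigma$. Extend it by zero on the orthogonal complement, and call the result $B$.

Define $A^*$ by $(A^*_cF)_c=B(F,0)$. This family is stable. For balanced $\nu$ we have $R_{A^*}\nu=-B(0,\gamma\nu)$, which has norm at most $\gamma\|\nu\|$. Apply this to $\nu=\nu_u$.
\end{proof}

\subsection{A good fit remains good on long words}

\begin{lemma}\label{lem:transfer}
For every stable family $A$ and every $s\geq0$,
\[
\cL_s(A)\leq(s+1)\bigl(\cL_{t+1}(A)+8\gamma^2\bigr).
\]
\end{lemma}

\begin{proof}
In an orthonormal basis of $\cH^\Sigma$, the coordinates of $R_A\nu$ have the form $\nu g_\alpha$, for some column vectors $g_\alpha$. We have $\|Y\delta_x\|_\cH=1$ for every state $x$. By stability, $R_A\delta_x$ has norm at most $2$. Therefore
\begin{equation}\label{eq:columns}
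\sum_\alpha\|g_\alpha\|^2=\sum_x\|R_A\delta_x\|_{\cH^\Sigma}^2\leq4n .
\end{equation}

For $u=u_1\cdots u_s$, telescoping gives
\[
\nu_u=\sum_{i=1}^s\nu_{u_i}P_{u_{i+1}\cdots u_s}.
\]
Let $u$ be uniform. Since $\pi$ is stationary, $\bbE_c\nu_c=0$. So the $i$-th term has mean zero given the letters $u_{i+1},\dots,u_s$, and these letters determine all later terms. The cross terms in $\bbE_{|u|=s}(\nu_ug_\alpha)^2$ therefore vanish, and
\[
\cL_s(A)=\sum_{i=0}^{s-1}\ell_i,\qquad\text{where }\ \ell_i:=\sum_\alpha\bbE_c\,e_i(\nu_c,g_\alpha)\geq0 .
\]
The terms with $i\leq t$ sum to at most $\cL_{t+1}(A)$. For $i>t$, Lemma~\ref{lem:mono} and~\eqref{eq:columns} give
\[
\ell_i\leq\ell_t+\eta_t\cdot2\cdot4n\leq\cL_{t+1}(A)+8\gamma^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extrapolate}]
Assume~\eqref{eq:measured}. Then $\|\hat h_u-h_u\|_\cH\leq2\gamma$ for $|u|\leq t+2$. By the triangle inequality and~\eqref{eq:stable}, every stable $A$ satisfies
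\[
\bigl|\hat\cL(A)^{1/2}-\cL_{t+1}(A)^{1/2}\bigr|\leq6\gamma .
\]
Comparing $\hat A$ with the family $A^*$ of Lemma~\ref{lem:exists}, we get
\[
\cL_{t+1}(\hat A)^{1/2}\leq(\sqrt2+6+1+6)\gamma\leq15\gamma .
\]
By Lemma~\ref{lem:transfer}, $\cL_s(\hat A)^{1/2}\leq16\gamma\sqrt{s+1}$ for all $s$.

Now let $d_s^2:=\bbE_{|u|=s}\|\tilde h_u-h_u\|_\cH^2$, so that $d_0=0$. We have
\[
\tilde h_{uc}-h_{uc}=\hat A_c(\tilde h_u-h_u)+(\hat A_ch_u+h_c-h_{uc})+(\hat h_c-h_c).
\]
Take root mean squares over independent uniform $u\in\Sigma^s$ and $c\in\Sigma$. By stability the first term contributes at most $d_s$, so
\[
d_{s+1}\leq d_s+16\gamma\sqrt{s+1}+2\gamma .
\]
Hence $d_s\leq18\gamma s^{3/2}$. Finally, for $|v|=t$,
\[
\tilde f(uv)-f(uv)=(\tilde h_u-h_u)(v)+\hat f(v)-f(v).
\]
Over the words of length $s\geq t$, the root mean square of this error is at most $d_{s-t}+\gamma\leq20\gamma s^{3/2}$.
\end{proof}

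\section{Proofs of the main results}\label{sec:proofs}

The link between $f$ and the labels is the following. If $y$ is a synchronizing word that sends every state to $x$, then $\pi P_y=\delta_x$, and so
\begin{equation}\label{eq:reset}
f(yw)=\varphi(x\cdot w)\qquad\text{for every word }w .
\end{equation}
The learner can draw a long random word $y$ by itself. Through $\tilde f$, it then has access to the automaton started from a random state of the core.

\subsection{Predicting the labels}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
By Theorem~\ref{thm:gap} we may assume that the transitions are regular. Put
\[
\theta=\epsilon^2/32,\qquad J=\lceil n/\theta\rceil,\qquad S=\bigl\lceil3n\log(n^5J/\theta)\bigr\rceil .
\]
Let $t$ be the least integer for which $\gamma^2=n\eta_t$ satisfies
\begin{equation}\label{eq:choice}
400\,J\,\gamma^2(S+m)^3\leq\theta .
\end{equation}
Then $t=O(\log(nm/\epsilon))$, so $r^t$ is polynomial in $n$, $m$ and $1/\epsilon$.

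If $m<3t+2$, then $\lceil r^m\log(r^m/\epsilon)\rceil$ examples contain every word of $\Sigma^m$ with probability at least $1-\epsilon$, and we return the table of their labels.

Otherwise, compute $\tilde f$ by Proposition~\ref{prop:extrapolate} with $\beta=\epsilon/4$, and condition on its conclusion. Draw independent uniform words $y_1,\dots,y_J$ of length $S$. Each map $\iota:\Sigma^t\to[J]$ defines a candidate
\[
H_\iota(uw):=\operatorname{sign}\tilde f(y_{\iota(u)}w),\qquad u\in\Sigma^t,\ w\in\Sigma^{m-t},
\]
with $\operatorname{sign}0=1$. We return a candidate that makes the fewest mistakes on a fresh sample. It can be found in polynomial time, since each value $\iota(u)$ is optimized separately, on the examples that start with $u$.

We first show that a good candidate exists. For the analysis only, let $X_1,\dots,X_J$ be independent with law $\pi$, and put $x_i=X_i\cdot y_i$. The states $x_1,\dots,x_J$ are again independent with law $\pi$. Choose $\iota$ so that $x_{\iota(u)}=x_0\cdot u$ whenever this is possible. Let $uw$ be uniform in $\Sigma^m$. By~\eqref{eq:reset}, $H_\iota(uw)$ is correct unless one of the following occurs.
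\begin{itemize}
\item The state $x_0\cdot u$ is not among $x_1,\dots,x_J$. By Lemma~\ref{lem:mix}, this has probability at most $\eta_t+\sum_x\pi(x)(1-\pi(x))^J\leq\eta_t+n/J\leq2\theta$.
\item Some $y_i$ is not synchronizing. By Lemma~\ref{lem:mix} and the choice of $S$, this has probability at most $\theta$.
\item For some $i$ we have $|\tilde f(y_iw)-f(y_iw)|\geq1$. Each $y_iw$ is a uniform word of length $S+m-t\geq t$. By Proposition~\ref{prop:extrapolate} and~\eqref{eq:choice}, this has probability at most $\theta$.
\end{itemize}
So the error of the best candidate has mean at most $4\theta$. By Markov's inequality, it is at most $16\theta/\epsilon=\epsilon/2$ with probability at least $1-\epsilon/4$.

There are at most $J^{r^t}$ candidates. Take a fresh sample of size $O\bigl(\epsilon^{-2}(r^t\log J+\log(1/\epsilon))\bigr)$. By Hoeffding's inequality, with probability at least $1-\epsilon/4$ all empirical errors are within $\epsilon/4$ of the true ones. The candidate returned then has error at most $\epsilon$. The total failure probability is at most $3\epsilon/4$.
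\end{proof}

\subsection{Reconstructing the automaton}

We need short words to reach the states and to distinguish them. For the first purpose we use the following consequence of the main theorem of Addario-Berry, Balle and Perarnau~\cite{ABP20}, which determines the diameter of the random $r$-out digraph.

\begin{lemma}[\cite{ABP20}]\label{lem:diameter}
There is a constant $K=K(r)$ such that w.h.p., whenever a state $y$ can be reached from a state $x$, it can be reached by a word of length at most $K\log n$.
\end{lemma}

For the second we recall an argument of Bassino, David and Nicaud~\cite{BDN12}. Write $x\sim_\ell y$ if $\varphi(x\cdot w)=\varphi(y\cdot w)$ for all words $w$ with $|w|\leq\ell$.

\begin{lemma}\label{lem:distinguish}
Fix any transitions, and let the labels be independent and uniform. Let $\ell\geq1$. With probability at least $1-n^42^{-\ell}$, any two states with $x\sim_\ell y$ are equivalent.
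\end{lemma}

\begin{proof}
If the relations $\sim_{\ell-1}$ and $\sim_\ell$ coincide, then by induction so do all later ones. Otherwise there are states $x\sim_{\ell-1}y$ that some word of length $\ell$ sends to states $x',y'$ with different labels.

Fix the quadruple $(x,y,x',y')$, and one word of length $\ell$ that sends $(x,y)$ to $(x',y')$. Let $(x_i,y_i)$ be the pair reached after $i$ letters. Suppose that a labelling satisfies $x\sim_{\ell-1}y$ and $\varphi(x')\neq\varphi(y')$. Then for $0\leq i<\ell$ we have $x_i\sim_{\ell-1-i}y_i$, but not $x_i\sim_{\ell-i}y_i$. Each edge $\{x_{i'},y_{i'}\}$ with $i'<i$ lies within a class of $\sim_{\ell-i}$, so these edges do not connect $x_i$ to $y_i$. Hence the $\ell$ edges $\{x_i,y_i\}$ form a forest, and the labelling is constant on each of them. The forest does not depend on the labelling, so this has probability $2^{-\ell}$. Sum over the quadruples.
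\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Put
\[
D_1=\lceil K\log n\rceil,\qquad D_2=\lceil5\log_2n\rceil,\qquad D=D_1+D_2+1,\qquad S=\lceil18\,n\log n\rceil .
\]
W.h.p.\ the transitions are regular, the conclusion of Lemma~\ref{lem:diameter} holds, and $\sim_{D_2}$ coincides with equivalence of states.

Let $t=O(\log n)$ be the least integer for which $\gamma^2=n\eta_t$ satisfies $400\,r^{D+1}\gamma^2(S+D)^3\leq1/n$. Choose $C$ so that $C\log n\geq3t+2$. Compute $\tilde f$ by Proposition~\ref{prop:extrapolate} with $\beta=1/n$, and draw a uniform word $y$ of length $S$.

By Lemma~\ref{lem:mix}, $y$ is synchronizing with probability at least $1-1/n$. Its image $x$ then lies in the core. By Markov's inequality, the expected number of words $w$ with $|w|\leq D$ and $|\tilde f(yw)-f(yw)|\geq1$ is at most
\[
\sum_{\ell\leq D}r^\ell\cdot400\,\gamma^2(S+\ell)^3\leq\frac1n .
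\]
So by~\eqref{eq:reset}, w.h.p.\ $\operatorname{sign}\tilde f(yw)=\varphi(x\cdot w)$ for all $|w|\leq D$.

For each word $u$ with $|u|\leq D_1+1$, we can thus compute the vector
\[
\Phi(u):=\bigl(\varphi(x\cdot uv)\bigr)_{|v|\leq D_2}.
\]
Two such vectors are equal if and only if the corresponding states are equivalent. The states $x\cdot u$ with $|u|\leq D_1$ make up the whole core. Return the automaton whose states are the distinct vectors $\Phi(u)$ with $|u|\leq D_1$. The letter $c$ sends $\Phi(u)$ to $\Phi(uc)$, and the label of $\Phi(u)$ is its entry at the empty word. This automaton is isomorphic to the reduced core. Since $r^D$ and $r^t$ are polynomial in $n$, the running time is polynomial in $n$ and $m$.
\end{proof}

\end{document}
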